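\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Jacobi fields and log-quasimodes]{Jacobi fields and the size of log-quasimodes on arbitrary compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constants, the largest $L^2\to L^q$ norm of the spectral projections onto windows of logarithmic width near a given frequency. The result holds on every compact Riemannian manifold for $2<q<q_c=2(n+1)/(n-1)$, and for $q=q_c$ if there are no conjugate points. The answer is expressed through the Jacobi equation along single geodesics. It yields a necessary and sufficient condition for the optimal gain $(\log\la)^{-1/2}$ throughout the subcritical range. It also shows that Sogge's subcritical bounds improve for shrinking windows if and only if there is no stable closed geodesic.
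\end{abstract}

\maketitle

\section{Introduction and main results}

Which feature of a compact manifold decides how large its log-quasimodes can be? For space forms, Huang and Sogge \cite{HS} found that it is the sign of the curvature. We give an answer that, for subcritical exponents, needs no geometric hypothesis. What matters is the Jacobi equation along individual geodesics, together with the way these geodesics wind around the manifold. This lets us replace the known sufficient conditions for logarithmic gains by necessary and sufficient ones.

We first recall what is known. Let $(M,g)$ be a smooth compact connected manifold without boundary, of dimension $n\ge2$. Let $P=\sqrt{-\Delta_g}$ and $\chi_I=\mathbf 1_I(P)$, and put
\[
d=n-1,\qquad q_c=\tfrac{2(n+1)}{n-1},\qquad \mu(q)=\tfrac d2\bigl(\tfrac12-\tfrac1q\bigr).
\]
Sogge \cite{S} proved that
\begin{equation}\label{sogge}
\|\chi_{[\la,\la+1]}\|_{2\to q}\lesssim\la^{\mu(q)},\qquad 2\le q\le q_c .
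\end{equation}
After earlier logarithmic gains in \cite{BS2,BHS}, Huang and Sogge \cite{HS} showed that for $2<q\le q_c$
\begin{equation}\label{flat}
\|\chi_{[\la,\la+1/\log\la]}\|_{2\to q}\lesssim(\la/\log\la)^{\mu(q)}
\end{equation}
if the sectional curvatures are nonpositive, and
\begin{equation}\label{opt}
\|\chi_{[\la,\la+1/\log\la]}\|_{2\to q}\lesssim\la^{\mu(q)}(\log\la)^{-1/2}
\end{equation}
if they are negative. No manifold can do better than \eqref{opt}. Recently Zhang \cite{Z} extended \eqref{flat} to manifolds without conjugate points and \eqref{opt} to Anosov geodesic flows, and he found the sharp gain for the class of $k$-fold products. Blair \cite{Bl} obtained subcritical gains from uniform lower bounds on the singular values of the linearized flow. For partially hyperbolic flows his gain is $(\log\la)^{-\frac12(q_c/q-1)}$ when $2(n+2)/n<q<q_c$.

To state our main result, we multiply $g$ by a large constant, so that balls of radius $10^3$ are nearly Euclidean. This does not affect Theorems \ref{T2}--\ref{T4}. Given a unit speed geodesic $\gamma$, choose a parallel orthonormal normal frame $e_1,\dots,e_d$, and let
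\[
x_\gamma(s,z)=\exp_{\gamma(s)}\Bigl(\sum z_ie_i(s)\Bigr),\qquad s\in\R,\quad z\in\R^d,\ |z|<1.
\]
In this frame the Jacobi equation reads $Y''+\mathcal R(s)Y=0$, with $\mathcal R(s)$ symmetric. Let $U(s,s')$ be the unitary propagator on $L^2(\R^d)$ of its quantization
\[
i\partial_sw=h(s)w,\qquad h(s)=\tfrac12\bigl(-\Delta_y+\langle\mathcal R(s)y,y\rangle\bigr).
\]
For $w(s,\cdot)=U(s,0)f$ we wrap the density $|w|^2$ around $M$:
\begin{equation}\label{nu}
\nu_{\gamma,f}(x)=\frac{\la^{d/2}}T\sum_{\substack{0\le s\le T,\ |z|<1\\ x_\gamma(s,z)=x}}|w(s,\la^{1/2}z)|^2 .
\end{equation}
Fix a small $a=a(n)>0$, and let $\mathcal V_\la$ be the span of the Hermite functions of degree at most $\la^a$. Define
\[
D_q(\la,T)=\sup\bigl\{\|\nu_{\gamma,f}\|_{L^{q/2}(M)}^{1/2}:\ \gamma\text{ a geodesic},\ f\in\mathcal V_\la,\ \|f\|_2=1\bigr\}.
\]
Finally, let $\Phi_t$ be the geodesic flow on $SM$, and let $\Lambda(T)=T+\sup_{|t|\le T}\|d\Phi_t\|_\infty$. Note that $\Lambda(T)\lesssim e^{CT}$.

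\begin{theorem}\label{T1}
Let $2<q\le q_c$. If $q=q_c$, assume that $M$ has no conjugate points. There are $c,C_0>0$ such that, uniformly for $\la\gg1$ and $1\le T\le c\log\la$,
\begin{equation}\label{main}
\sup_{|\tau-\la|\le C_0}\|\chi_{[\tau,\tau+1/T]}\|_{2\to q}\approx D_q(\la,T).
\end{equation}
If $q<q_c$, this holds more generally for all $T\ge1$ with $\Lambda(T)\le\la^c$.
\end{theorem}

The supremum in $\tau$ is needed because, on the sphere, most windows are empty. In \S3 we recover from \eqref{main} the bounds \eqref{flat} and \eqref{opt} in the generality of \cite{Z}. Since \eqref{main} is two-sided, it also tells us exactly when the optimal gain occurs.

\begin{theorem}\label{T2}
On any compact manifold, \eqref{opt} holds for every $q\in(2,q_c)$ if and only if
\begin{equation}\label{G}
\sup_{v\in SM}\int_0^\infty\|d\Phi_t(v)\|^{-\e}\,dt<\infty\qquad\text{for every }\e>0 .
\end{equation}
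If \eqref{G} holds and there are no conjugate points, then \eqref{opt} also holds for $q=q_c$. If $n=2$, then \eqref{opt} holds for every $q\in(2,6]$ if and only if \eqref{G} holds and there are no conjugate points.
\end{theorem}

Thus one expanding direction along each geodesic is enough. In particular, partially hyperbolic flows have the full gain $(\log\la)^{-1/2}$ for all $q\in(2,q_c)$.

We can also say exactly when there is any gain. Call a closed geodesic \emph{stable} if the powers of its linear Poincar\'e map are bounded.

\begin{theorem}\label{T3}
Let $2<q<q_c$. On any compact manifold the following are equivalent.
\begin{enumerate}
\item[(i)] There is no stable closed geodesic.
\item[(ii)] $\|\chi_{[\la,\la+\delta(\la)]}\|_{2\to q}=o(\la^{\mu(q)})$ whenever $\delta(\la)\to0$.
\item[(iii)] $\|\chi_{[\la,\la+1/\log\la]}\|_{2\to q}=o(\la^{\mu(q)})$.
\end{enumerate}
\end{theorem}

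That stable geodesics obstruct a gain goes back to the Gaussian beams of \cite{BB,R}. The converse confirms, for subcritical exponents, an expectation stated in \cite[\S1]{Bl}. For these exponents it also settles the question in \cite[\S4]{HS} of which manifolds admit an improvement of \eqref{sogge}.

Our last theorem sharpens the nonpositively curved case of \cite{HS}. Call a geodesic \emph{flat} if $\mathcal R\equiv0$ along all of it.

\begin{theorem}\label{T4}
Assume that the sectional curvatures are nonpositive, and let $2<q\le q_c$.
\begin{enumerate}
\item[(a)] If there is no flat geodesic, then \eqref{opt} holds. If there is one and $q<q_c$, then \eqref{opt} fails.
\item[(b)] The left side of \eqref{flat} is $o((\la/\log\la)^{\mu(q)})$ if and only if there is no closed flat geodesic.
\end{enumerate}
\end{theorem}

Part (a) gives \eqref{opt} on all compact locally symmetric spaces of noncompact type, whatever their rank.

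Let us indicate how the proof differs from those in \cite{HS,Z}, which estimate microlocalized wave kernels for long times. For subcritical exponents we use no such kernels. As in Kato's theory of smooth operators \cite{Ka}, we pass from spectral windows to the $L^q_xL^2_t$ norm of a propagator. In this norm the successive passages of a wave through a point add as positive quantities, and this is the origin of \eqref{nu}. We then extract Gaussian-type beams from the initial data one at a time, in the spirit of profile decompositions such as \cite{BV}. The Kakeya--Nikodym inequality of Blair and Sogge \cite{BS1} gives a power saving for what remains. At $q=q_c$ we add the height decomposition of \cite{BS2,HS}.

Theorem \ref{T1} is proved in \S2, and the other three theorems in \S3. In \S4 we say what is left open. Three local lemmas about beams are proved in the appendix.

\section{Proving the two-sided estimates}

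Throughout, $2<q\le q_c$ and $\mu=\mu(q)$. We use three small numbers $a\gg\e\gg c$, of which $a$ and $\e$ depend only on $n$. We set $K=\la^\e$ and assume that $\Lambda(T)\le\la^c$. This covers $T\le c'\log\la$ for small $c'$. Let
\[
H=-(\Delta_g+\la^2)/2\la,\qquad \|u\|_H=\|u\|_2+\|Hu\|_2 .
\]
Summing \eqref{sogge} over unit bands with the Cauchy--Schwarz inequality gives
\begin{equation}\label{sob}
\|u\|_q\lesssim\la^{\mu}\|u\|_H .
\end{equation}

Let $\|v\|_{KN}$ be the supremum of the $L^2$ norms of $v$ over the $2\la^{-1/2}$-neighborhoods of unit geodesic segments. Fix $p$ with $2(n+2)/n<p<q_c$. By \cite[Theorem 1.1]{BS1}, if $\tau\in[\la/2,2\la]$ and $\|(\Delta_g+\tau^2)^kv\|_2\lesssim\tau^k$ for $0\le k\le n$, then
\begin{equation}\label{BS}
\|v\|_p\lesssim\la^{\mu(p)}\bigl(\|v\|_{KN}+\la^{-d/4}\bigr)^{q_c/p-1}.
\end{equation}
The cited theorem assumes $\|v\|_2=1$. To get \eqref{BS}, apply it to $v_0$ and to $v+v_0$. Here $v_0=b(x)e^{i\tau\dist(x,x_0)}$, and $b$ is a large fixed bump function supported in a punctured normal ball, so that $\|v_0\|_{KN}\lesssim\la^{-d/4}$.

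\subsection{Beams}
Let $R$ be a power of $\la$ with $\la^c\le R\le\la^{O(a)}$. The exponents in $\la^{O(a)}$ and $R^{O(1)}$ will always have implied constants depending only on $n$. A function $W(s,y)$ on $\R\times\R^d$ is \emph{$R$-tame} if its $s$-support lies in an interval of length $10$ and
\[
|\partial^\beta W|\le C_{\beta,N}R^{1+|\beta|}(1+|y|/R)^{-N}\quad\text{for all }\beta,N,
\]
with constants that are uniform over the family under discussion. Fix a cutoff $0\le\zeta\le1$ supported in $|z|<1$ and equal to $1$ near $0$. The associated \emph{$R$-tame beam} is
\[
B_\gamma W\bigl(x_\gamma(s,z)\bigr)=\la^{d/4}e^{i\la s}\zeta(z)W(s,\la^{1/2}z),
\]
extended by zero. We call errors \emph{negligible} if they are $O(\la^{-N})$ for all $N$, with all derivatives, and we usually omit them. Up to such errors $\|B_\gamma W\|_2\approx\|W\|_2$, and the beam is supported in a tube of radius $\la^{-1/2}R^2$.

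Our first lemma says that beams propagate according to $U$. Let $\mathcal L=-i\partial_s+h(s)$ and
\[
W_t(s,\cdot)=U(s,s-t)W(s-t,\cdot),\qquad\text{so that } i\partial_tW_t=\mathcal LW_t .
\]

\begin{lemma}\label{prop}
If $W$ is $R$-tame and $|t|\le10T$, then $W_t$ is $R^{O(1)}$-tame, and
\[
\|e^{-itH}B_\gamma W-B_\gamma W_t\|_H+\sum_{j=1,2}\|H^jB_\gamma W-B_\gamma\mathcal L^jW\|_2\le\la^{-1/2}R^{O(1)}.
\]
\end{lemma}

The second says that concentration in a tube is detected by beams.

\begin{lemma}\label{detect}
There is a family $\mathcal A_0$ of $K^{O(1)}$-tame beams, bounded in $L^2$, such that
\[
\|u\|_{KN}^2\lesssim K^{-1/2}+\sup_{\phi\in\mathcal A_0}|\langle u,\phi\rangle|\qquad\text{if }\|u\|_H\le1 .
\]
\end{lemma}

The third is geometric. Two oriented geodesic segments of length at most $10$ are \emph{$\theta$-separated} if their lifts to $SM$ are at distance at least $\theta$.

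\begin{lemma}\label{geom}
Let $0<r,\theta\le1$.
\begin{enumerate}
\item[(a)] The $r$-tubes about three pairwise $\theta$-separated segments intersect in a set of volume $O(r^n/\theta)$.
\item[(b)] If $\phi,\phi'$ are $R$-tame beams along $\theta$-separated segments, then $|\langle\phi,\phi'\rangle|\le R^{O(1)}\la^{-1/2}/\theta$.
\item[(c)] Suppose that $\dist(\dot\gamma(0),\dot\gamma'(0))\le\la^{-1/2}R$, and that $W'$ is $R$-tame and supported in $|s|\le4$. Then, up to a negligible error, $B_{\gamma'}W'=B_\gamma W$ with $W$ being $R^{O(1)}$-tame and supported in $|s|\le5$.
\end{enumerate}
\end{lemma}

We postpone the proofs to the appendix. If $f\in\mathcal V_\la$ is a unit vector, Lemma \ref{prop} shows that $w(s)=U(s,0)f$ obeys the tame bounds with $R=\la^{O(a)}$ for $|s|\le10T$. Since $q\ge2$ and the terms in \eqref{nu} are nonnegative, a change of variables gives, up to a negligible error,
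\begin{equation}\label{lq}
D_q(\la,T)\gtrsim\la^\mu T^{-1/2}\|w\|_{L^q([0,T]\times\R^d)}.
\end{equation}
Taking $f$ to be the standard Gaussian, we get
\begin{equation}\label{triv}
D_q(\la,T)\gtrsim\la^\mu T^{-1/2}.
\end{equation}
So errors of size $\la^{\mu-\kappa}$, $\kappa>0$, are harmless once $c$ is small in terms of $\kappa$.

\subsection{Subcritical upper bounds}
For functions $v(t,x)$ write
\[
\|v\|_X=\Bigl\|\Bigl(\int_0^T|v(t,\cdot)|^2dt\Bigr)^{1/2}\Bigr\|_q\le T^{1/2}\sup_t\|v(t)\|_q .
\]
The main step is an estimate for sums of polynomially many beams.

\begin{proposition}\label{sum}
Let $K\le R\le K^{O(1)}$. Let $F=\sum_{j\le m}\phi_j$, where $m\le R$ and the $\phi_j$ are $R$-tame beams supported in a common unit ball. If $\|F\|_2\lesssim1$, then $\|e^{-itH}F\|_X\lesssim T^{1/2}D_q(\la,T)$.
\end{proposition}

\begin{proof}
We start with a single $K^{O(1)}$-tame profile $W$. For fixed $t$ the map $x_\gamma$ is injective on the part of the tube that carries $B_\gamma W_t$. So, with $\sigma=s-t$,
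\[
\int_0^T|B_\gamma W_t(x)|^2dt\le T\int\nu_{\gamma(\sigma+\cdot),\,W(\sigma,\cdot)}(x)\,d\sigma .
\]
As $\e\ll a$, each $W(\sigma,\cdot)$ lies in $\mathcal V_\la$ up to an error that is negligible in every Schwartz seminorm. Minkowski's inequality in $L^{q/2}$ therefore gives
\begin{equation}\label{one}
\|B_\gamma W_t\|_X\le T^{1/2}D_q\|W\|_2 .
\end{equation}

Now write $\phi_j=B_{\gamma_j}W_j$. Parametrize $\gamma_j$ so that $\gamma_j(0)$ is the point of its chord nearest to the center $x_0$ of the ball. We may take $W_j$ to be supported in $|s|\le4$. Let $R_1=R^A$, where $A=A(n)$ is large, and let $\varrho=\la^{-1/2}R_1$. Join $j$ and $k$ if $\dist(\dot\gamma_j(0),\dot\gamma_k(0))\le\varrho$, and call the connected components \emph{clusters}. Each cluster $\mathcal C$ has diameter at most $m\varrho$. So by Lemma \ref{geom}(c)
\[
F_{\mathcal C}=\sum_{j\in\mathcal C}\phi_j=B_{\gamma_{\mathcal C}}W_{\mathcal C},\qquad W_{\mathcal C}\ \text{is }R_1^{O(1)}\text{-tame}.
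\]

The function $\dist(\cdot,x_0)^2$ is strictly convex near $x_0$. Hence the tangent vector at the nearest point of a chord is a Lipschitz function of any other tangent vector of the chord. It follows that the segments $\gamma_j([t-4,t+4])$ from different clusters are $c_1\varrho$-separated for $t=0$, and $c_1\varrho/\Lambda(T)$-separated for $0\le t\le T$. In particular, by Lemma \ref{geom}(b),
\begin{equation}\label{orth}
\sum_{\mathcal C}\|F_{\mathcal C}\|_2^2\le\|F\|_2^2+R^{O(1)}/R_1\lesssim1 .
\end{equation}
Here the exponent $O(1)$ does not depend on $A$.

Let $v_j(t)$ be $B_{\gamma_j}(W_j)_t$, cut off to a tube of radius $r=\la^{-1/2}R^{O(1)}$ outside which it is negligible. Put $v_{\mathcal C}=\sum_{j\in\mathcal C}v_j$. By Lemma \ref{prop} and \eqref{sob}, both $v_{\mathcal C}(t)$ and $B_{\gamma_{\mathcal C}}(W_{\mathcal C})_t$ differ from $e^{-itH}F_{\mathcal C}$ by at most $\la^{\mu-1/2}R_1^{O(1)}$ in $L^q$. Let $\Omega_t$ be the set where tubes from three different clusters meet at time $t$. By Lemma \ref{geom}(a),
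\[
|\Omega_t|\lesssim m^3r^n\Lambda(T)/\varrho\le\la^{-d/2}R^{O(1)}/R_1 .
\]
Since $|v_j|\le\la^{d/4}R^{O(1)}$ and $q\le6$, we can fix $A$ so that
\[
\Bigl\|\sum_j v_j(t)\Bigr\|_{L^q(\Omega_t)}\le\la^\mu R^{O(1)}R_1^{-1/6}\le\la^\mu/R .
\]
Off $\Omega_t$ we have $|\sum v_{\mathcal C}|^2\le2\sum|v_{\mathcal C}|^2$. Thus Minkowski's inequality and \eqref{one} yield
\[
\|e^{-itH}F\|_X^2\lesssim TD_q^2\sum_{\mathcal C}\|F_{\mathcal C}\|_2^2+T\la^{2\mu}R^{-2}.
\]
We conclude by \eqref{orth} and \eqref{triv}.
\end{proof}

\begin{proposition}\label{dec}
Let $|\tau-\la|\le K^{1/10}$, and let $u=\chi_{[\tau,\tau+1/T]}u$ satisfy $\|u\|_2=1$. Then $u=u_1+u_2$, where
\[
\|u_1\|_q\lesssim D_q(\la,T)\quad(2<q\le q_c),\qquad \|u_2\|_q\lesssim\la^{\mu(q)-\kappa(q)}\quad(2<q<q_c),
\]
and $\kappa(q)>0$ does not depend on $c$.
\end{proposition}

\begin{proof}
Let $E=(\tau^2-\la^2)/2\la$, so that the $H$-spectrum of $u$ lies in $[E,E+2/T]$. Take $0\le b\in C_0^\infty((0,1/4))$ with $\int b=1$, and put
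\[
Q=\hat b(T(H-E))=\frac1T\int b(t/T)e^{itE}e^{-itH}\,dt .
\]
Since $|\hat b|\ge1/2$ on $[0,2]$, we have $u=Qf$ with $\|f\|_2\le2$. Using a finite partition of unity, it suffices to decompose $Q(\psi f)$, where $\psi$ is smooth, real and supported in a unit ball.

Consider the functions $\psi\,B_\gamma W_{-t}$ with $B_\gamma W\in\mathcal A_0$ and $0\le t\le T$. After division by a constant they form a family $\mathcal A$ of $K^{O(1)}$-tame beams of norm at most $1$. Start with $r=f$. As long as some $\phi\in\mathcal A$ has $|\langle r,\phi\rangle|>1/K$, replace $r$ by $r-\langle r,\phi\rangle\phi$. Each step lowers $\|r\|_2^2$ by at least $K^{-2}$. So after at most $4K^2$ steps we have
\[
f=F+r,\qquad\|r\|_2\le2,\qquad\sup_{\phi\in\mathcal A}|\langle r,\phi\rangle|\le1/K,
\]
where $F$ is a sum of at most $4K^2$ bounded multiples of elements of $\mathcal A$.

Let $u_1=Q(\psi F)$. By the Cauchy--Schwarz inequality, $\|u_1\|_q\lesssim T^{-1/2}\|e^{-itH}\psi F\|_X$. By Proposition \ref{sum}, this is $O(D_q)$.

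Let $u_2=Q(\psi r)$. For $\phi=B_\gamma W\in\mathcal A_0$, Lemma \ref{prop} gives
\[
|\langle u_2,\phi\rangle|\le\sup_{0\le t\le T}|\langle r,\psi e^{itH}\phi\rangle|\lesssim K^{-1}+\la^{-1/2}K^{O(1)}\lesssim K^{-1}.
\]
Also $\|(H-E)^ku_2\|_2\lesssim_k1$, and so $\|u_2\|_H\lesssim K^{1/10}$. Applying Lemma \ref{detect} to a constant multiple of $K^{-1/10}u_2$, we get $\|u_2\|_{KN}^2\lesssim K^{-1/4}$. Since $\Delta_g+\tau^2=-2\la(H-E)$, we can use \eqref{BS}, which gives a power saving in $L^p$. By \eqref{sob} at frequency $\tau$ we also have $\|u_2\|_{q_c}\lesssim\la^{\mu(q_c)}$. Interpolating with this bound and with $\|u_2\|_2\lesssim1$ completes the proof.
\end{proof}

Put $N(r)=\sup_{|\tau-\la|\le r}\|\chi_{[\tau,\tau+1/T]}\|_{2\to q}$. For $q<q_c$, Proposition \ref{dec} and \eqref{triv} give
\begin{equation}\label{up}
N(K^{1/10})\lesssim D_q(\la,T).
\end{equation}

\subsection{The critical exponent}
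We now prove \eqref{up} for $q=q_c$ and $T\le c\log\la$, assuming that there are no conjugate points. Let $u$ be as in Proposition \ref{dec}, let $\kappa=\kappa(p)$, and let
\[
A_+=\{|u|\ge\la^{d/4+\kappa/4}\},\qquad A_-=M\setminus A_+ .
\]
At each point $|u|\le2|u_1|$ or $|u|\le2|u_2|$. Since $p\mu(p)=d(p-2)/4$, $d(q_c-2)/4=1$ and $q_c-p<4$,
\begin{equation}\label{low}
\int_{A_-}|u|^{q_c}\lesssim\|u_1\|_{q_c}^{q_c}+\la^{(d/4+\kappa/4)(q_c-p)}\|u_2\|_p^p\lesssim D_{q_c}^{q_c}+\la^{1-\kappa}.
\end{equation}
The last term is harmless, because $\mu(q_c)=1/q_c$.

On $A_+$ we follow \cite[\S2.1]{HS}, which adapts an argument of Bourgain \cite{Bou}. Fix $\rho\in\mathcal S(\R)$ with $|\rho|\ge1$ on $[-1,2]$ and $\operatorname{supp}\hat\rho\subset(-\frac12,\frac12)$. Then $u=\rho(T(\tau-P))f$ with $\|f\|_2\le1$. Split the integral
\[
|\rho|^2(T(\tau-P))=\frac1{2\pi T}\int\widehat{|\rho|^2}(t/T)e^{it(\tau-P)}dt=G_0+G_1
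\]
with a fixed smooth cutoff to a neighborhood of $t=0$, so that $G_0$ is the local part. Then
\[
\|G_0\|_{q_c'\to q_c}\lesssim T^{-1}\la^{2/q_c},\qquad\|G_1\|_{1\to\infty}\lesssim\la^{d/2}e^{CT}.
\]
The first bound follows from the unit band estimates. The second is B\'erard's kernel bound \cite{Be}, which holds in the absence of conjugate points by Bonthonneau \cite{Bo}; see also \cite{Ke}. Let $\mathcal I=\|u\|_{L^{q_c}(A_+)}$. By duality with a function supported in $A_+$, and then by Chebyshev's inequality,
\[
\mathcal I^2\lesssim T^{-1}\la^{2/q_c}+\la^{d/2}e^{CT}|A_+|^{2/q_c}\le T^{-1}\la^{2/q_c}+\la^{-\kappa/2}e^{CT}\mathcal I^2 .
\]
For small $c$ the last term can be absorbed. Together with \eqref{low} and \eqref{triv}, this proves \eqref{up}.

\subsection{Lower bounds}
Here $M$ is arbitrary and $2<q\le q_c$. Let $f\in\mathcal V_\la$ be a unit vector and $w(s)=U(s,0)f$. Fix $b\in C_0^\infty((-1,1))$ with $\|b\|_2=1$, and put $W=b(s)w(s,y)$ and $F=B_\gamma W$. Then $\mathcal L^jW=(-i)^jb^{(j)}w$, so Lemma \ref{prop} gives $\|H^jF\|_2\lesssim1$ for $j\le2$. Also $W_t=b(s-t)w$, so up to a negligible error
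\[
T\nu_{\gamma,f}\le\int_{-1}^{T+1}|B_\gamma W_t|^2dt .
\]
Let $X'$ be the norm $X$ with $[0,T]$ replaced by $[-1,T+1]$. By Lemma \ref{prop} and \eqref{sob},
\[
\|\nu_{\gamma,f}\|_{q/2}^{1/2}\lesssim T^{-1/2}\|e^{-itH}F\|_{X'}+\la^{\mu-1/4}.
\]

Suppose that $v$ has $P$-spectrum in $[\la-r,\la+r]$, where $r\le K$. With $\rho$ as above, Plancherel's theorem in $t$ and Minkowski's inequality give
\[
\|e^{-itH}v\|_{X'}^2\lesssim T^2\int\|\hat\rho(T(H-E))v\|_q^2\,dE\lesssim TN(r)^2\|v\|_2^2 .
\]
Split $F=F_1+F_2+F_3$ according as $|P-\la|$ lies in $[0,C_0]$, $(C_0,K^{1/10}]$ or $(K^{1/10},\infty)$. Then $\|F_2\|_2\lesssim1/C_0$ and $\|F_3\|_H\lesssim K^{-1/10}$. We use the last display for $F_1$ and $F_2$, and \eqref{sob} for $F_3$. After absorbing the power savings by \eqref{triv}, we get
\begin{equation}\label{down}
D_q(\la,T)\lesssim N(C_0)+C_0^{-1}N(K^{1/10}),
\end{equation}
with a constant independent of $C_0$. For large $C_0$, \eqref{up} and \eqref{down} give Theorem \ref{T1}. \qed

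\section{Characterizing geometries by their log-quasimodes}

Unless stated otherwise we take $T=c\log\la$. Windows of length $1/T$ are unions of boundedly many windows of length $1/\log\la$. So by Theorem \ref{T1} it suffices to study $D_q$.

\subsection{Estimates for the Jacobi equation}
Let $S(s,s')$ be the symplectic solution operator of the Jacobi equation, so that $\|S(s,s')\|\approx\|d\Phi_{s-s'}(\dot\gamma(s'))\|$. Let $J(s,s')\ge\|S(s,s')\|$ be the product of its $d$ largest singular values. Let $Y_{s'}$ be the matrix solution with $Y_{s'}(s')=0$ and $Y_{s'}'(s')=I$. Put
\[
\Theta(s,s')=|\det Y_{s'}(s)|=\Theta(s',s),\qquad\alpha=\tfrac12-\tfrac1q,\qquad I_k=[k,k+1].
\]
When $\Theta\ne0$, the kernel of the metaplectic operator $U(s,s')$ has modulus $(2\pi)^{-d/2}\Theta^{-1/2}$ (see \cite[Ch.~4]{F}). Hence
\begin{equation}\label{disp}
\|U(s,s')\|_{q'\to q}\lesssim\Theta(s,s')^{-\alpha}.
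\end{equation}
Although $\Theta$ vanishes at conjugate points, it is never much smaller than $J$ on average.

\begin{lemma}\label{theta}
If $0<\beta<1/d$, then $\int_{I_k}\int_{I_l}\Theta^{-\beta}\lesssim J(k,l)^{-\beta}$. If there are no conjugate points and $|k-l|\ge3$, then $\Theta\gtrsim J(k,l)$ on $I_k\times I_l$.
\end{lemma}

\begin{proof}
Let $Y$ be a Lagrangian matrix solution. This means that $Y^TY'$ is symmetric and $\vol_Y=\det(Y^TY+Y'^TY')^{1/2}>0$. We claim that
\begin{equation}\label{claim}
\int_{I_k}|\det Y|^{-\beta}\lesssim\vol_Y(k)^{-\beta},
\end{equation}
and that $|\det Y|\approx\vol_Y(k)$ on $I_k$ if $\det Y\ne0$ on $[k-1,k+2]$.

By approximation we may assume that $Y'(k)$ is invertible. Let $C$ be the solution with $C(k)=I$ and $C'(k)=0$, which is close to $I$ on $[k-1,k+2]$. Then
\[
Y(s)=C(s)X(s)Y'(k),\qquad X(s)=Y(k)Y'(k)^{-1}+\int_k^s(C^TC)^{-1}.
\]
The matrix $X$ is symmetric, and its ordered eigenvalues $x_j(s)$ increase with speed between $1/2$ and $2$. Moreover,
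\[
|\det Y(s)|\approx\vol_Y(k)\prod_j\frac{|x_j(s)|}{(1+x_j(k)^2)^{1/2}} .
\]
The $(-\beta d)$th power of each factor has a bounded integral over $I_k$, so H\"older's inequality gives \eqref{claim}. If no $x_j$ vanishes on $[k-1,k+2]$, each factor is comparable to $1$ on $I_k$. This proves the claim.

By the symplectic polar decomposition, there is a Lagrangian solution $Z$ with $\vol_Z(k)=1$ and $\vol_Z(l)=J(k,l)$. For $Y=Y_{s'}$, the Wronskian $Z^TY'-Z'^TY$ is constant and equal to $Z(s')^T$. Evaluating it at $k$ shows that $\vol_Y(k)\ge|\det Z(s')|$. Now apply \eqref{claim} to $Y$ on $I_k$, and then to $Z$ on $I_l$. This gives the first assertion. In the second case, the claim and symmetry show that $\Theta$ is constant on $I_k\times I_l$ up to a bounded factor, so the first assertion applies.
\end{proof}

Let $f\in\mathcal V_\la$ be a unit vector, $w(s)=U(s,0)f$, and $w_k=\|w\|_{L^q(I_k\times\R^d)}$. Let $g_{kl}$ be the norm of
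\[
v\mapsto\int_{I_l}U(s,s')v(s')\,ds',\qquad L^{q'}(I_l\times\R^d)\to L^q(I_k\times\R^d).
\]
We have $\Theta\approx|s-s'|^d$ for $|s-s'|\le1$. So the usual proof of Strichartz estimates gives $w_k\lesssim1$ and $g_{kl}\lesssim1$ for $2\le q\le q_c$. Furthermore,
\begin{equation}\label{gkl}
g_{kl}\lesssim\|S(k,l)\|^{-\kappa}\quad\text{for some }\kappa=\kappa(q)>0
\end{equation}
if $q<q_c$, and also if $q=q_c$ and there are no conjugate points. Indeed, for $q$ near $2$, \eqref{disp} and Lemma \ref{theta} give $g_{kl}\lesssim\|\Theta^{-\alpha}\|_{L^q(I_k\times I_l)}\lesssim J(k,l)^{-\alpha}$. The other $q<q_c$ follow by interpolation with $q_c$, and the critical case follows from the second part of the lemma.

For an interval $I$, let $\nu_I$ be $\la^{d/2}$ times the sum in \eqref{nu}, taken over $s\in I$. Thus $\nu_{[0,T]}=T\nu_{\gamma,f}$. For any finite set $\mathcal K$ of integers, a change of variables, $TT^*$ and Schur's test give
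\begin{equation}\label{schur}
\la^{-2\mu}\sum_{k\in\mathcal K}\|\nu_{I_k}\|_{q/2}\lesssim\sum_{k\in\mathcal K}w_k^2\le\max_{l\in\mathcal K}\sum_{k\in\mathcal K}g_{kl}.
\end{equation}

One can do better if the geodesic does not return. Let $I\subset[0,10T]$ have integer endpoints and length $L$. Call $I$ \emph{$\theta$-free} if $\dist(\dot\gamma(s),\dot\gamma(s'))\ge\theta$ for all $s,s'\in I$ with $|s-s'|\ge1$. In that case
\begin{equation}\label{free}
\la^{-2\mu}\|\nu_I\|_{q/2}\le C\Bigl(\sum_{I_k\subset I}w_k^q\Bigr)^{2/q}+C_{L,\theta}\la^{-1/10}.
\end{equation}
To see this, treat even and odd $k$ separately. Each $\nu_{I_k}$ is $O(\la^{d/2+O(a)})$ and is negligible outside a tube of radius $\la^{-1/2+O(a)}$. By Lemma \ref{geom}(a), three of these tubes meet only on a set of volume $C_{L,\theta}\la^{-n/2+O(a)}$. This set contributes $C_{L,\theta}\la^{-1/q+O(a)}$ to the left side. Elsewhere $(\sum\nu_{I_k})^{q/2}\lesssim\sum\nu_{I_k}^{q/2}$, up to a negligible error.

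Finally, if there are no conjugate points, then for every $T\ge1$
\begin{equation}\label{str}
\|w\|_{L^q([0,T]\times\R^d)}\lesssim T^{1/q-\mu}.
\end{equation}
As in \cite{Z}, this comes from fractional integration. With $Y=Y_{-1}$, we have
\[
Y_{s'}(s)=Y(s)\Bigl(\int_{s'}^s(Y^TY)^{-1}\Bigr)Y(s')^T,\qquad s,s'\ge0.
\]
Put $\omega(s)=\int_0^s|\det Y|^{-2/d}$. Minkowski's determinant inequality gives
\[
\Theta(s,s')^{-\alpha}\le\bigl(\omega'(s)\omega'(s')\bigr)^{\mu}|\omega(s)-\omega(s')|^{-2\mu}.
\]
By \eqref{disp}, $TT^*$ and the Hardy--Littlewood--Sobolev inequality in the variable $\omega$, the norm of $w$ in $L^{1/\mu}_sL^q_y$ is bounded. Since $1/\mu\ge q$, \eqref{str} follows. By H\"older's inequality it implies $\sum_{k<T}w_k^2\lesssim T^{1-2\mu}$. Hence $D_q\lesssim(\la/T)^\mu$, which is \eqref{flat} for manifolds without conjugate points.

\subsection{Proof of Theorem \ref{T2}}
If \eqref{G} holds, then \eqref{gkl} and \eqref{schur} give $D_q\lesssim\la^\mu T^{-1/2}$. This proves all the positive assertions.

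For the converse, let $f$ be the standard Gaussian, and let $Z$ be the complex matrix solution with $Z(0)=I$ and $Z'(0)=iI$. Then
\begin{equation}\label{gauss}
|w(s,y)|=\pi^{-d/4}|\det Z|^{-1/2}e^{-\frac12\langle(ZZ^*)^{-1}y,y\rangle},\qquad\|w(s)\|_q^q=c_q|\det Z|^{-(q-2)/2}.
\end{equation}
Suppose that \eqref{opt} holds for some $q\le q_c$. By \eqref{lq} and \eqref{down}, letting $\la\to\infty$, we get
\begin{equation}\label{Zint}
\sup_\gamma\int_0^\infty|\det Z(s)|^{-(q-2)/2}ds<\infty .
\end{equation}
Since $|\det Z(s)|\lesssim\|S(s,0)\|^d$, taking $q$ close to $2$ gives \eqref{G}.

Now let $n=2$, and suppose that there are conjugate points. For some $\ell$, the vectors whose geodesic has a point conjugate to its initial point before time $\ell$ form a nonempty open set. By Poincar\'e recurrence, some orbit returns to this set at arbitrarily large times. By Sturm's separation theorem, $\operatorname{Im}Z$ has infinitely many positive zeros along that orbit. As $(\arg Z)'=|Z|^{-2}$, this contradicts \eqref{Zint} for $q=6$. \qed

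\subsection{Proof of Theorem \ref{T3}}
Clearly (ii) implies (iii). Along a stable closed geodesic, $S(s,0)$ and its inverse are bounded. So \eqref{gauss} gives $|w|\gtrsim1$ for $|y|\le1$ and all $s$. Then $\nu_{\gamma,f}\gtrsim\la^{d/2}$ on the $\la^{-1/2}$-tube about the geodesic, and $D_q\gtrsim\la^\mu$. Thus (iii) implies (i).

Assume (i), and let $\eta>0$. We claim that every $v\in SM$ has a neighborhood $O_v$ and an integer $L_v$ such that, for large $\la$,
\begin{equation}\label{block}
\|\nu_{[k,k+L_v]}\|_{q/2}\le\eta L_v\la^{2\mu}\qquad\text{whenever }\dot\gamma(k)\in O_v .
\end{equation}
If $v$ is not periodic, choose $L_v$ so large that $L_v^{2/q-1}$ is much smaller than $\eta$. Segments of length $L_v$ that start near $v$ are $\theta$-free for some fixed $\theta>0$. So \eqref{block} follows from \eqref{free} and $w_k\lesssim1$.

If $v$ is periodic, the powers of its Poincar\'e map are unbounded. By the Jordan form, their norms tend to infinity. Hence $\|S(k,l)\|\to\infty$ as $|k-l|\to\infty$ along this geodesic. For large $L_v$, the quantity $\max_l\sum_k\|S(k,l)\|^{-\kappa}$, with $0\le k,l<L_v$, is therefore much smaller than $\eta L_v$. This persists near $v$, and \eqref{block} follows from \eqref{gkl} and \eqref{schur}.

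Cover $SM$ by finitely many $O_v$, and fix $T$ larger than the corresponding $L_v$. For any geodesic we can cover $[0,T]$ by consecutive intervals as in \eqref{block}, of total length at most $2T$. Thus $D_q(\la,T)^2\le2\eta\la^{2\mu}$ for large $\la$. The constants in \eqref{main} do not depend on $T$, and $\delta(\la)\le1/T$ eventually. So (ii) follows. \qed

\subsection{Proof of Theorem \ref{T4}}
Let $\mathfrak r=-\tr\mathcal R\ge0$. This vanishes only where $\mathcal R$ does. By comparison, the symmetric matrix $\mathcal U=Y_{s'}'Y_{s'}^{-1}$ satisfies $0\le\mathcal U\le C$ for $s\ge s'+1$. By the Riccati equation,
\[
\mathfrak r=(\tr\mathcal U)'+\tr\mathcal U^2\le(\tr\mathcal U)'+C\,\partial_s\log\Theta .
\]
Integrating gives $\Theta(s,s')\gtrsim\exp(c_1\int_{s'}^s\mathfrak r)$ for such $s$. So by \eqref{disp}, for $2<q\le q_c$,
\begin{equation}\label{ric}
g_{kl}\lesssim\exp\Bigl(-c_1\alpha\Bigl|\int_l^k\mathfrak r\Bigr|\Bigr).
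\end{equation}
If there is no flat geodesic, compactness gives an $\ell$ such that $\int_0^\ell\mathfrak r$ has a positive lower bound over all geodesics. Then \eqref{schur} and \eqref{ric} give \eqref{opt}.

Along a flat geodesic, $U$ is the free evolution. Let $f$ be the normalization of $e^{-|y|^2/2T}$, which lies in $\mathcal V_\la$ up to a negligible error. Then $|w|\gtrsim T^{-d/4}$ for $0\le s\le T$ and $|y|\le T^{1/2}$. By \eqref{lq}, $D_q\gtrsim\la^\mu T^{-1/2}T^{1/q-\mu}$. Since $1/q>\mu$ for $q<q_c$, this proves (a). If the flat geodesic is closed, then $\nu_{\gamma,f}\gtrsim(\la/T)^{d/2}$ on a tube of radius $(T/\la)^{1/2}$, so $D_q\gtrsim(\la/T)^\mu$.

Finally, suppose that there is no closed flat geodesic, and fix an integer $L$. By compactness there is a $\theta>0$ such that every segment of length $L$ is $\theta$-free or has $\int\mathfrak r\ge\theta$. Cover $[0,T]$ by consecutive intervals of length $L$. By \eqref{schur} and \eqref{ric}, those that are not $\theta$-free contribute at most $C_L$ to $\la^{-2\mu}\|\nu_{[0,T]}\|_{q/2}$. By \eqref{free}, H\"older's inequality and \eqref{str}, the others contribute at most
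\[
C(T/L)^{2\alpha}T^{2/q-2\mu}+o(1)=CL^{-2\alpha}T^{1-2\mu}+o(1).
\]
Since $2\mu<1$, we get $\limsup_{\la\to\infty}(T/\la)^\mu D_q\lesssim L^{-\alpha}$. Letting $L\to\infty$ proves (b). \qed

\section{Some remaining problems}

We have not determined the critical norm on manifolds with conjugate points. There we have the lower bound \eqref{down}, and the matching upper bound \eqref{low} on the set where $|u|\le\la^{d/4+\kappa/4}$. At greater heights, waves that refocus at a point come into play. We do not know whether \eqref{main} survives or needs a second term. In particular, the critical estimates of \cite{Z} for general products do not follow from our results.

It would also be interesting to know whether Gaussians $f$ always realize $D_q$ up to a constant. All the lower bounds for $D_q$ in \S3 come from Gaussians. Finally, our method stops at the Ehrenfest time. It says nothing about the conjectures in \cite[\S4]{HS} on polynomially thin windows in negative curvature.

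\section{Appendix: Local analysis of beams}

In the Fermi coordinates $(s,z)$ the first order coefficients of $\Delta_g$ are $O(|z|)$, and
\begin{equation}\label{fermi}
g^{ss}=1+\langle\mathcal R(s)z,z\rangle+O(|z|^3),\quad g^{si}=O(|z|^2),\quad g^{ij}=\delta^{ij}+O(|z|^2).
\end{equation}
All derivatives of the coefficients are bounded uniformly in $\gamma$.

\begin{proof}[Proof of Lemma \ref{prop}]
Conjugation by $U(s,s')$ acts on the vector of operators $(y,D_y)$ by the matrix $S(s,s')$. So $U(s,s')$ has norm $O_k(\|S(s,s')\|^k)$ with respect to $\sum_{|\beta|+|\beta'|\le k}\|y^\beta\partial^{\beta'}f\|_2$. For $|s-s'|\le10T$ we have $\|S\|\lesssim\Lambda(T)^{10}\le R^{10}$. Derivatives of $U$ in $s$ or $s'$ only produce factors of $h$. By Sobolev's inequality, $W_t$ is therefore $R^{O(1)}$-tame.

Substituting $z=\la^{-1/2}y$ in \eqref{fermi} gives, up to a negligible error,
\[
HB_\gamma W=B_\gamma\mathcal LW+\la^{-1/2}B_\gamma\mathcal EW .
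\]
Here $\mathcal E$ is a second order operator in $(s,y)$ whose coefficients and their derivatives are $O((1+|y|)^3)$. Thus $\mathcal EW$ and $\mathcal LW$ are $R^{O(1)}$-tame. Using the identity once and twice gives the bounds for $H^j$. Applying it to $W_t$ and using Duhamel's formula gives
\[
\|e^{-itH}B_\gamma W-B_\gamma W_t\|_2\le\la^{-1/2}R^{O(1)}.
\]
The same estimate for $\mathcal LW$, together with $(\mathcal LW)_t=\mathcal LW_t$, controls $H$ applied to this difference.
\end{proof}

\begin{proof}[Proof of Lemma \ref{detect}]
A Kakeya--Nikodym tube is contained in a set $\{|s|\le1,\ |y|\le2\}$, where $y=\la^{1/2}z$. Let
\[
V(s,y)=\la^{-d/4}\psi_0(s)\psi_1(y/K)\,u(x_\gamma(s,\la^{-1/2}y)),
\]
where $\psi_0$ and $\psi_1$ are bump functions, $\psi_0=1$ on $[-2,2]$, and $\psi_1=1$ near $0$. The flat analog of $H$ has symbol
\[
h_0(\sigma,\eta)=(\sigma^2-\la^2)/2\la+|\eta|^2/2 .
\]
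By elliptic regularity, $\|\nabla^ju\|_2\lesssim\la^j$ for $j\le2$. So by \eqref{fermi}, replacing $H$ with $h_0(D)$ costs $O(K^2)$ in $L^2$ on the support of $V$. Commuting with the cutoffs, we find
\[
h_0(D)V=V_0+K^{-1}\nabla_y\cdot V_1,\qquad\|V_0\|_2\lesssim K^2,\quad\|V_1\|_2\lesssim1 .
\]
Consequently,
\begin{equation}\label{weight}
\iint m\,|\hat V|^2\,d\sigma d\eta\lesssim1,\qquad m=1+\frac{h_0^2}{(K^2+|\eta|/K)^2}.
\end{equation}

Use sharp Fourier cutoffs to write $V=V_++V_-+V'+V''$. Here $V_\pm$ corresponds to $|\eta|\le K^3$ and $|\sigma\mp\la|\le2K^7$, $V'$ to the rest of $|\eta|\le K^3$, and $V''$ to $|\eta|>K^3$. On the support of $\hat V'$ we have $|h_0|\gtrsim K^7$, so $\|V'\|_2\lesssim K^{-5}$. On the support of $\hat V''$,
\[
m\gtrsim1+K^2(|\eta|-\varrho_\sigma)^2,\qquad\varrho_\sigma^2=\max(\la^2-\sigma^2,0)/\la .
\]
Let $0\le\psi_2\le1$ be a bump function equal to $1$ for $|y|\le2$. The integrals of translates of $|\hat\psi_2|$ over spheres are uniformly bounded. Hence
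\[
\sup_{\sigma,\eta'}\int_{|\eta|>K^3}|\hat\psi_2(\eta'-\eta)|\,m(\sigma,\eta)^{-1}d\eta\lesssim K^{-1}.
\]
By the Cauchy--Schwarz inequality and \eqref{weight}, $\|\psi_2V''\|_2\lesssim K^{-1/2}$.

Let $\psi=\psi_3(s)\psi_2(y)$, where $0\le\psi_3\in C_0^\infty((-2,2))$ equals $1$ on $[-1,1]$. The integral of $|u|^2$ over the tube is at most a constant times
\[
\langle V,\psi V\rangle\le|\langle V,\psi V_+\rangle|+|\langle V,\psi V_-\rangle|+O(K^{-1/2}).
\]
By Bernstein's inequality, $\psi V_\pm=e^{\pm i\la s}W_\pm$ with $W_\pm$ being $K^{O(1)}$-tame and bounded in $L^2$. These profiles define beams $\phi_+$ along $\gamma$ and $\phi_-$ along the reversed geodesic. The volume density is $1+O(|z|^2)$, so $\langle V,\psi V_\pm\rangle=\langle u,\phi_\pm\rangle+O(1/\la)$. Let $\mathcal A_0$ consist of all the beams that arise in this way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{geom}]
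(a) We may assume that $r\ll\theta$, since each tube has volume $O(r^d)$. At a common point of the tubes, the three directions make pairwise angles $\gtrsim\theta$. They cannot all be nearly opposite to one another, so two of them make an angle in $[c_1\theta,\pi-c_1\theta]$. At our scale these two geodesics separate linearly. Their tubes therefore meet along a length $O(r/\theta)$.

(b) Cut the beams off to tubes of radius $r=\la^{-1/2}R^2$. Again we may assume that $r\ll\theta$. Let $(s,z)$ and $(s',z')$ be the two Fermi coordinate systems. If $\partial_ss'\ge1/2$ somewhere on the intersection of the tubes, then the angle there lies in $[c_1\theta,\pi/2]$. As in (a), the intersection has volume $O(r^n/\theta)$, which gives the bound. Otherwise $\partial_s(s-s')\ge1/2$ throughout the intersection. We then integrate by parts once in $s$ against $e^{i\la(s-s')}$. This gains $\la^{-1}$ and costs at most $\la^{1/2}R^{O(1)}$.

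(c) Let $\delta=\la^{-1/2}R$. After rotating $W'$, we may assume that the two frames at $s=0$ are $O(\delta)$ apart. The coordinates $(s',z')$ depend smoothly on $(s,z)$ and on the initial frame of $\gamma'$. So $(s'-s,z'-z)$ and all its derivatives are $O(\delta)$. On $z=0$ we have $|\nabla s'|^2=1+O(\delta^2)$ by \eqref{fermi}, and $|\nabla s'-\dot\gamma|=O(\delta)$. Hence
\[
\partial_ss'(s,0)=\langle\dot\gamma,\nabla s'\rangle=1+O(\delta^2).
\]
Thus $\partial_ss'(s,0)-1$ vanishes to second order as a function of the initial frame, and so its $s$-derivatives are also $O(\delta^2)$. It follows that $\la(s'-s-s'(0,0))$ and all its derivatives in $(s,y)$ are $O(R^2+R|y|)$. Similarly, $\la^{1/2}z'-y$ and its derivatives are $O(R)$. After cutting $W'$ off to $|y|\le R^2$, we can take $W=e^{i\la(s'-s)}W'(s',\la^{1/2}z')$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} V. M. Babi\v c and V. S. Buldyrev, \emph{Short-wavelength diffraction theory}, Springer, 1991.

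\bibitem{BV} P. B\'egout and A. Vargas, Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation, \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem{Be} P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, \emph{Math. Z.} 155 (1977).

\bibitem{Bl} M. D. Blair, Nonconcentration of eigenfunctions in microlocal Kakeya--Nikodym norms: a phase space approach, arXiv:2607.28882.

\bibitem{BHS} M. D. Blair, X. Huang and C. D. Sogge, Improved spectral projection estimates, arXiv:2211.17266.

\bibitem{BS1} M. D. Blair and C. D. Sogge, Refined and microlocal Kakeya--Nikodym bounds of eigenfunctions in higher dimensions, \emph{Comm. Math. Phys.} 356 (2017); arXiv:1510.07724.

\bibitem{BS2} M. D. Blair and C. D. Sogge, Logarithmic improvements in $L^p$ bounds for eigenfunctions at the critical exponent in the presence of nonpositive curvature, \emph{Invent. Math.} 217 (2019).

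\bibitem{Bo} Y. Bonthonneau, The $\Theta$ function and the Weyl law on manifolds without conjugate points, \emph{Doc. Math.} 22 (2017); arXiv:1603.05697.

\bibitem{Bou} J. Bourgain, Besicovitch type maximal operators and applications to Fourier analysis, \emph{Geom. Funct. Anal.} 1 (1991).

\bibitem{F} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton Univ. Press, 1989.

\bibitem{HS} X. Huang and C. D. Sogge, Curvature and sharp growth rates of log-quasimodes on compact manifolds, \emph{Invent. Math.} 239 (2025); arXiv:2404.13734.

\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).

\bibitem{Ke} B. Keeler, A logarithmic improvement in the two-point Weyl law for manifolds without conjugate points, arXiv:1905.05136.

\bibitem{R} J. V. Ralston, On the construction of quasimodes associated with stable periodic orbits, \emph{Comm. Math. Phys.} 51 (1976).

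\bibitem{S} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, \emph{J. Funct. Anal.} 77 (1988).

\bibitem{Z} C. Zhang, Sharp logarithmic improvements for spectral projections, arXiv:2612.01971.

\end{thebibliography}

\end{document}
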